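\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Fatou's theorem fails in the Thurston compactification}
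\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary values of holomorphic discs in Teichm\"uller space. By theorems of Kerckhoff--Masur--Smillie and Masur, almost every radius of a Teichm\"uller disc converges in the Thurston compactification to a uniquely ergodic lamination. We show that neither the convergence nor the unique ergodicity extends to general holomorphic discs. For all but finitely many surfaces, including every closed surface of genus at least five, there is a holomorphic disc for which almost every radius has no limit, and almost every ending lamination is not uniquely ergodic.
\end{abstract}

\maketitle

\section{Introduction}

The Teichm\"uller space $\T(S)$ of an orientable surface $S=S_{g,p}$ with $3g-3+p\ge1$ has two classical compactifications. Bers \cite{Ber70} realized $\T(S)$ as a bounded domain in $\CC^{3g-3+p}$ whose boundary points are Kleinian groups. Thurston \cite{FLP79} attached to it the sphere $\PML(S)$ of projective measured laminations, producing a closed ball $\overline{\T(S)}$. The first compactification is adapted to complex analysis, and the second to hyperbolic geometry and the mapping class group.

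A holomorphic map $f\colon\DD\to\T(S)$ is a holomorphic family of marked Riemann surfaces over the unit disc. By Fatou's theorem, it has a radial limit in the Bers compactification at almost every $\zeta\in\partial\DD$. Shiga \cite{Shi84} showed that almost every such limit is either an interior point or a totally degenerate group without accidental parabolics. In the second case the radius determines a minimal filling ending lamination, and its accumulation points in $\overline{\T(S)}$ are transverse measures on that lamination; see Proposition \ref{prop:shiga}. Only the measure is left undetermined.

\begin{question*}
Does every holomorphic map $f\colon\DD\to\T(S)$ have radial limits in $\overline{\T(S)}$ almost everywhere? Are its ending laminations uniquely ergodic almost everywhere?
\end{question*}

Both answers are yes when $\T(S)$ has dimension one. They are also yes for Teichm\"uller discs: Kerckhoff, Masur and Smillie \cite{KMS86} proved that almost every direction is uniquely ergodic, and Masur \cite{Mas82} proved that the corresponding rays converge. Kaimanovich and Masur \cite{KM96} reached the same two conclusions for non-elementary random walks. Miyachi \cite{Miy24} proved a Fatou theorem for bounded holomorphic functions \emph{on} $\T(S)$, and Miyachi and \v Sari\'c \cite{MS19} showed that Teichm\"uller discs in the universal Teichm\"uller space extend continuously to its Thurston boundary.

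Individual Teichm\"uller rays can fail to converge. Lenzhen \cite{Len08} gave the first example, and examples with minimal vertical foliation appear in \cite{LLR18,CMW19,BLMR20}. By \cite{KMS86}, such rays form a null set in every Teichm\"uller disc. We know of no earlier statement of the Question in print, and of no answer for any Teichm\"uller space of dimension at least two. Our main theorem answers it for all but finitely many surfaces.

\begin{introthm}\label{thm:main}
Suppose that $S=S_{g,p}$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $g=0$, and $p\ge12$ is even;
\item[(ii)] $g\ge1$ and $g+\lfloor p/4\rfloor\ge5$;
\item[(iii)] $g=0$, and $p$ is odd and sufficiently large.
\end{enumerate}
Then there is a holomorphic map $f\colon\DD\to\T(S)$ such that, for almost every $\zeta\in\partial\DD$, the path $f(r\zeta)$ has no limit in $\overline{\T(S)}$ as $r\to1$. In case (i), such maps are dense among all holomorphic maps $\DD\to\T(S)$, and $f(0)$ can be prescribed.
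\end{introthm}

We sketch the construction for the sphere with twelve punctures. Two punctures are the ends of a flat cylinder. The other ten are placed far apart along it, so that the nine curves between them are pinched. Neighboring points take turns performing Brownian motion until the gap between them reaches a prescribed larger size. If the two points pass each other, the pinched curve between them is replaced. The intersection number of the old and new curves is exponential in a Brownian local time, whereas the twisting is large but only polynomial. As a result, logarithms of intersection numbers obey a max-plus recursion.

The fourth and sixth gaps are kept much larger than the others, so they rarely close. They cut the cylinder into three regions. Logarithmic intersection numbers grow faster in the two outer regions than in the middle one, in the ratio at least $5:4$. Whatever passes through the middle is therefore negligible, and the outer regions produce different transverse measures. At sparse times we let one outer region or the other get ahead. Poletsky's theory of discs then converts this random process into a single holomorphic map.

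It follows that the Kerckhoff--Masur--Smillie theorem does not extend to holomorphic families.

\begin{introcor}\label{cor:nue}
Let $f$ be as in Theorem \ref{thm:main}. For almost every $\zeta$, the radial limit of $f$ in the Bers compactification is a totally degenerate group whose ending lamination is minimal, filling, and not uniquely ergodic.
\end{introcor}

Boundary groups with accidental parabolics lie on countably many analytic hypersurfaces, so they form a pluripolar set. Non-unique ergodicity is not negligible in this sense.

\begin{introcor}\label{cor:polar}
Let $S$ be a sphere with an even number $p\ge12$ of punctures. The set of points of a Bers boundary of $\T(S)$ whose ending lamination is minimal, filling, and not uniquely ergodic is not pluripolar.
\end{introcor}

Our argument does not decide the Question for the finitely many remaining surfaces, which include the closed surfaces of genus two, three and four.

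Section \ref{sec:prelim} collects facts about the two boundaries, twisting, and lengths. Section \ref{sec:discs} gives a criterion for the existence of oscillating discs. Section \ref{sec:cylinder} studies a single Brownian move of two punctures, and Section \ref{sec:process} assembles these moves. Section \ref{sec:proof} proves the results stated above.

\section{Preliminaries}\label{sec:prelim}

A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves. Two curves \emph{cross} if $\I(\alpha,\beta)>0$. We write $\ell_X$ for hyperbolic length, and $|E|$ for the normalized Lebesgue measure of $E\subset\partial\DD$. Constants implicit in $O(\cdot)$ and $\asymp$ depend only on the surfaces and the covering map under discussion.

\subsection*{The two boundaries}
A sequence $X_n\in\T(S)$ converges to $[\mu]\in\PML(S)$ if there are $t_n>0$ with $t_n\ell_{X_n}(\alpha)\to\I(\mu,\alpha)$ for every curve $\alpha$. The next statement combines results of Shiga and Brock.

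\begin{proposition}\label{prop:shiga}
Let $f\colon\DD\to\T(S)$ be holomorphic. For almost every $\zeta\in\partial\DD$, one of the following holds as $r\to1$.
\begin{enumerate}
\item[(i)] $f(r\zeta)$ converges in $\T(S)$.
\item[(ii)] $f(r\zeta)$ converges in the Bers compactification to a totally degenerate group with minimal filling ending lamination $\lambda$, and every accumulation point of $f(r\zeta)$ in $\overline{\T(S)}$ is a projective measured lamination with support $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
We recall the argument of \cite{Shi84}. Radial limits exist almost everywhere in the Bers compactification. For each non-trivial non-peripheral $a\in\pi_1(S)$, the function $\operatorname{tr}^2a-4$ is bounded, holomorphic and nowhere zero along $f$. Its radial limits are therefore non-zero almost everywhere. Thus almost every limit has no accidental parabolics. A boundary group without accidental parabolics is totally degenerate \cite{Ber70}, and has a minimal filling ending lamination $\lambda$ \cite{Bon86}. By \cite[\S6]{Bro01}, if a sequence converges to this group in the Bers compactification and to $[\mu]$ in the Thurston compactification, then the support of $\mu$ is contained in $\lambda$.
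\end{proof}

\subsection*{Twisting}
For curves $\alpha,\beta$ crossing $\gamma$, let $d_\gamma(\alpha,\beta)$ be their annular projection distance \cite[\S2]{MM00}. It satisfies the triangle inequality. Let $T_\gamma$ be the Dehn twist about $\gamma$. Fix a pants decomposition $P$ and a word length $|\cdot|$ on the mapping class group. There is a constant $K$ such that the following hold whenever the terms are defined.
\begin{enumerate}
\item[(T1)] If $\I(\alpha,\beta)=0$, then $d_\gamma(\alpha,\beta)\le K$.
\item[(T2)] If $d_\gamma(\alpha,\beta)>K$, then $d_\beta(\alpha,\gamma)\le K$.
\item[(T3)] $\bigl|d_\gamma(\alpha,T_\gamma^j\alpha)-|j|\bigr|\le K$.
\item[(T4)] If $\alpha\in\varphi P$ and $\beta\in\psi P$, then $d_\gamma(\alpha,\beta)\le K(1+|\varphi^{-1}\psi|)$.
\end{enumerate}
Here (T2) is Behrstock's inequality \cite{Beh06}, and the others are in \cite[\S2]{MM00}.

Sequences of curves with large twisting were used to construct non-uniquely ergodic laminations in \cite{Gab09,LLR18,BLMR20}. We need two lemmas about them. The first is a familiar use of (T2); compare \cite{CLM12}.

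\begin{lemma}\label{lem:sequence}
Let $\gamma^0,\dots,\gamma^J$ be curves such that consecutive ones cross and $d_{\gamma^j}(\gamma^{j-1},\gamma^{j+1})>2K$ for $0<j<J$. If $\I(\sigma,\gamma^J)=0$ and $\sigma$ crosses $\gamma^j$, then $d_{\gamma^j}(\sigma,\gamma^{j+1})\le K$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. If $\sigma$ does not cross $\gamma^{j+1}$, apply (T1). Otherwise $j+1<J$, and $d_{\gamma^{j+1}}(\sigma,\gamma^{j+2})\le K$ by induction. Hence $d_{\gamma^{j+1}}(\sigma,\gamma^j)>K$, and (T2) applies.
\end{proof}

In the next lemma some of the four holes may be punctures.

\begin{lemma}\label{lem:four}
There is $M_0$ with the following property. Let $\gamma\ne\gamma^+$ be curves in a four-holed sphere $W\subset S$, and let $\Theta\ge1$. Let $\sigma$ be a curve in $S$ which either does not cross $\gamma^+$ or satisfies $M_0\le d_{\gamma^+}(\gamma,\sigma)\le\Theta$. Set
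\[ J=\I(\sigma,\partial W)+\I(\sigma,\gamma^+)+\mathbf 1_{\sigma=\gamma^+}. \]
Then, for a uniform constant $C$,
\[ C^{-1}\I(\gamma,\gamma^+)\,J\le\I(\sigma,\gamma)\le C\,\Theta\,\I(\gamma,\gamma^+)\,J. \]
\end{lemma}

\begin{proof}
Use geodesic representatives. If $\sigma$ misses the interior of $W$, all three terms vanish. Otherwise, label the curves in $W$ by slopes so that $\gamma^+=1/0$ and $\gamma=p/q$. Then $\I(\gamma,\gamma^+)=2|q|$.

Each component of $\sigma\cap W$ is a curve or an essential arc. It can be made disjoint from exactly one curve in $W$, say the one of slope $a/b$. It then meets the curve of slope $a'/b'$ either $|ab'-a'b|$ or $2|ab'-a'b|$ times. The number of arcs is $\frac12\I(\sigma,\partial W)$, so $J\asymp\sum(1+|b|)$, where the sum is over the components.

A component with $b=0$ meets $\gamma$ in $\asymp|q|$ points. A component with $b\neq0$ meets $\gamma$ in $\asymp|q|\,|b|\,|a/b-p/q|$ points. Such a component crosses $\gamma^+$ and is disjoint from the curve of slope $a/b$, so
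\[ d_{\gamma^+}(\gamma,\sigma)=\tfrac12\,|a/b-p/q|+O(1). \]
For $M_0$ large this gives $1\le|a/b-p/q|=O(\Theta)$. Summing over the components proves the lemma.
\end{proof}

We fix $M=M_0+2K+1$ for the rest of the paper.

\subsection*{Lengths}
Suppose that the curves of a pants decomposition $P$ have length at most $1$ on $X$. Let $\operatorname{tw}_X(\eta,\gamma)$ be the annular distance between $\eta$ and a geodesic of $X$ perpendicular to $\gamma$. Choi, Rafi and Series \cite[Lemma 7.2]{CRS08} proved that every curve $\eta\notin P$ satisfies
\begin{equation}\label{eq:crs}
\ell_X(\eta)=\sum_{\gamma\in P}\I(\eta,\gamma)\Bigl(2\log\frac1{\ell_X(\gamma)}+\ell_X(\gamma)\operatorname{tw}_X(\eta,\gamma)+O(1)\Bigr).
\end{equation}
We also use two standard inequalities for extremal length \cite{Msk85,Min93}:
\begin{equation}\label{eq:ext}
\Ext_X(\alpha)\le\tfrac12\ell_X(\alpha)e^{\ell_X(\alpha)/2},\qquad \I(\alpha,\beta)^2\le\Ext_X(\alpha)\Ext_X(\beta).
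\end{equation}

\section{Oscillating discs}\label{sec:discs}

Let $\Omega\subset\CC^n$ be a bounded domain. A \emph{closed disc} is a map $\overline\DD\to\Omega$ that is holomorphic near $\overline\DD$. For an open set $G\subset\Omega$, define
\[ \omega(X,G)=\sup\bigl\{\,|\{\zeta\in\partial\DD:f(\zeta)\in G\}|\ :\ f\text{ a closed disc},\ f(0)=X\bigr\}. \]
Thus $0\le\omega\le1$, and $\omega=1$ on $G$.

\begin{theorem}[\cite{Pol91,BS92}]\label{thm:poletsky}
The function $-\omega(\cdot,G)$ is plurisubharmonic on $\Omega$.
\end{theorem}

The next lemma is the gluing construction that underlies this theorem; compare \cite[Lemma 3.1]{DF12}.

\begin{lemma}\label{lem:glue}
Let $f$ be a closed disc, let $I_1,\dots,I_L\subset\partial\DD$ be disjoint closed arcs, and let $G_l\subset\Omega$ be open sets with $\omega(f(\zeta),G_l)>1-\epsilon$ for all $\zeta\in I_l$. Then $f$ can be approximated, uniformly on compact subsets of $\DD$, by closed discs $F$ with $F(0)=f(0)$ and
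\[ \sum_l|\{\zeta\in I_l:F(\zeta)\notin G_l\}|<2\epsilon. \]
\end{lemma}

\begin{proof}
A disc that witnesses the hypothesis at $f(\zeta)$ can be translated to nearby centers. Subdivide the arcs and discard a set of arbitrarily small measure. We may then assume that for each $l$ there are a map $h_l$, holomorphic near $\overline\DD$ with $h_l(0)=0$, and a finite union $E_l$ of closed arcs, such that
\[ |E_l|>1-\epsilon,\qquad f(I_l)+h_l(\overline\DD)\subset\Omega,\qquad f(I_l)+h_l(E_l)\subset G_l. \]
Let $\chi\colon\partial\DD\to[0,1]$ be continuous, zero off $\bigcup I_l$, and equal to $1$ on arcs $I'_l\subset I_l$ of nearly the same length. Put $H(\zeta,\xi)=h_l(\chi(\zeta)\xi)$ for $\zeta\in I_l$, and $H(\zeta,\xi)=0$ for other $\zeta$. The values of $f(\zeta)+H(\zeta,\xi)$ on $\partial\DD\times\overline\DD$ form a compact set $Z\subset\Omega$.

Approximate $H$ uniformly by a finite sum $\sum_{j\ge1}a_j(\zeta)\xi^j$, where the $a_j$ are Laurent polynomials. For large $\nu$, set
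\[ F(\zeta)=f(\zeta)+\sum_ja_j(\zeta)\zeta^{\nu j}. \]
This map is holomorphic, has $F(0)=f(0)$, and tends to $f$ on compact subsets of $\DD$ as $\nu\to\infty$. On a thin annulus $r_0\le|\zeta|\le1$, independent of $\nu$, its values are close to $Z$. So $F$ is a closed disc in $\Omega$ for large $\nu$. Finally, $F(\zeta)\in G_l$ if $\zeta\in I'_l$ and $\zeta^\nu\in E_l$, and the measure of this set of $\zeta$ tends to $|I'_l||E_l|$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $G(\pi,j)\subset\Omega$ be open sets, indexed by labels $\pi$ and integers $j\ge1$. Suppose that:
\begin{enumerate}
\item[(a)] $\omega(X,G(\pi,j+1))>1-2^{-j}$ for all $X\in G(\pi,j)$;
\item[(b)] $\omega\bigl(X,\bigcup_\pi G(\pi,j)\bigr)=1$ for all $X\in\Omega$ and all $j$.
\end{enumerate}
Then every closed disc $f_0$ can be approximated on compact subsets of $\DD$ by holomorphic maps $f\colon\DD\to\Omega$ with $f(0)=f_0(0)$ and the following property. There are radii $r_j\to1$ such that, for almost every $\zeta$, some label $\pi$ satisfies $f(r_j\zeta)\in G(\pi,j)$ for all large $j$.
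\end{proposition}

\begin{proof}
We construct closed discs $f_j$ and finite families $\mathcal I_j$ of disjoint labelled closed arcs, such that $f_j$ maps each arc with label $\pi$ into $G(\pi,j)$. Start with $\mathcal I_0=\emptyset$.

Given $f_j$, assign the target $G(\pi,j+1)$ to each arc of $\mathcal I_j$ with label $\pi$. Add further disjoint arcs, with target $\bigcup_\pi G(\pi,j+1)$, until the total measure exceeds $1-2^{-j}$. Let $f_{j+1}$ be given by Lemma \ref{lem:glue} with $\epsilon=2^{-j}$. The points of the arcs that $f_{j+1}$ maps into their targets form a relatively open set of measure greater than $1-3\cdot2^{-j}$. Inside it we choose $\mathcal I_{j+1}$, of total measure greater than $1-4\cdot2^{-j}$, so that subarcs of arcs of $\mathcal I_j$ keep their labels.

Once $f_j$ is chosen, pick $r_j\in(1-2^{-j},1)$ with $f_j(r_jI)\subset G(\pi,j)$ for each $I\in\mathcal I_j$ with label $\pi$. Make all later approximations so close on $r_j\overline\DD$ that the limit $f$ exists, maps $r_j\overline\DD$ into $\Omega$, and satisfies the same inclusions. By the Borel--Cantelli lemma, almost every $\zeta$ lies in an arc of $\mathcal I_j$ for all large $j$. Its label is then eventually constant.
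\end{proof}

\section{Points on a cylinder}\label{sec:cylinder}

Fix $m\ge3$, set $N=2m+4$, and let $\Sigma$ be the sphere with $N+2\ge12$ punctures. Each $u\in\CC^N$ with $\re u_1>\dots>\re u_N$ determines the surface
\[ (\CC/2\pi i\ZZ)\setminus\{u_1,\dots,u_N\}. \]
The set of such $u$ is convex, so these surfaces can be marked continuously. This defines an open holomorphic map $u\mapsto\Psi(u)\in\T(\Sigma)$.

For $1\le k\le N-1$, let $c_k$ be the circle around the cylinder between $u_k$ and $u_{k+1}$. These curves form a pants decomposition $P$. Let $\bar c_k$ be the boundary of a neighborhood of the image of the segment $[u_k,u_{k+1}]$.

The \emph{gaps} of $x\in\RR^N$ are the numbers $x_k-x_{k+1}$. If they are all at least $10$ and $\varphi\in\Mod(\Sigma)$, we define the open set
\[ U(\varphi,x)=\bigl\{\varphi\Psi(u):|\re u_l-x_l|<1\text{ and }|\im u_l|<4\text{ for all }l\bigr\}. \]

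\subsection{Lengths in covers}
A branched cover $S\to\Sigma$ of the underlying closed surfaces is \emph{admissible} if it is branched only over punctures, every puncture of $S$ lies over a puncture, and every other point over a puncture has local degree two. The identity is admissible. Pulling back complex structures gives a holomorphic map $\T(\Sigma)\to\T(S)$, $X\mapsto\widetilde X$. We fix an admissible cover, and let $L_X(\eta)$ be the total hyperbolic length on $\widetilde X$ of the preimage of a curve $\eta$.

\begin{lemma}\label{lem:length}
Let $X=\Psi(u)$, where $|\im u_l|<4$ for all $l$ and the numbers $y_k=\re(u_k-u_{k+1})$ are sufficiently large. Then every curve $\eta\notin P$ satisfies
\[ L_X(\eta)\asymp\sum_k\I(\eta,c_k)\Bigl(\log y_k+\frac{d_{c_k}(\eta,\bar c_k)}{y_k}\Bigr). \]
\end{lemma}

\begin{proof}
First consider the identity cover. The flat annulus between $u_k$ and $u_{k+1}$ gives $\ell_X(c_k)=O(1/y_k)$. The points at flat distance between $1$ and $2$ from the segment $[u_k,u_{k+1}]$ form an annulus, which gives $\Ext_X(\bar c_k)=O(y_k)$. By \eqref{eq:ext}, $\ell_X(c_k)\asymp1/y_k$.

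By the Schwarz lemma, the hyperbolic density is at most twice the inverse of the flat distance to the nearest $u_l$. Hence $\ell_X(\bar c_k)=O(\log y_k)$. Applying \eqref{eq:crs} to $\bar c_k$ gives $\ell_X(c_k)\operatorname{tw}_X(\bar c_k,c_k)=O(\log y_k)$. In \eqref{eq:crs} for $\eta$, we may therefore replace $\operatorname{tw}_X(\eta,c_k)$ by $d_{c_k}(\eta,\bar c_k)$ at the cost of a bounded factor. This proves the estimate.

Next consider the closed hyperelliptic surface $Y$ branched over all $N+2$ punctures. The two outer pairs of pants lift to annuli, and the others lift to pairs of pants. The lifts of the $c_k$ therefore form a pants decomposition of $Y$, once parallel curves are identified. Each lift of $c_k$ crosses a lift of $\bar c_k$. The three upper bounds above pass to these lifts, by lifting the annuli and by the Schwarz lemma. So the same argument applies on $Y$.

It remains to compare the combinatorial terms. Intersection numbers of full preimages are twice those on $\Sigma$. Put $\eta$ in Dehn--Thurston normal form with respect to $P$, so that it winds only in annuli around the $c_k$, and lift it. A strand winding $t$ times around $c_k$ gives strands winding $\theta_kt+O(1)$ times around a lift of $c_k$. Here $\theta_k=1/2$ for even $k$, $\theta_k=2$ for $k\in\{1,N-1\}$, and $\theta_k=1$ otherwise. Thus annular distances are multiplied by $\theta_k$, up to a bounded error. This proves the estimate for the length $L^Y_X$ associated with $Y$.

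Finally, an admissible cover of degree $\nu$ satisfies
\[ \tfrac\nu2\,L^Y_X(\eta)\le L_X(\eta)\le\nu\,\ell_X(\eta). \]
The second inequality holds because filling in punctures decreases lengths. For the first, consider the quotient orbifold of $Y$, whose cone points have order two. By admissibility, the map from $\widetilde X$ to this orbifold lifts to a holomorphic map $\HH\to\HH$ of universal covers. It therefore does not increase lengths.
\end{proof}

\subsection{Pushes}
Let $x'$ be obtained from $x\in\RR^N$ by adding $s>0$ to $x_k$ and subtracting $s$ from $x_{k+1}$. Assume that all gaps of $x$ and $x'$ are at least $10$. Write $y_0=x_k-x_{k+1}$ and $y=y_0+2s$. Let $B_t$ be a standard planar Brownian motion started at $0$, and set
\[ \beta_t=y_0+\re B_t,\qquad T=\inf\{t:|\beta_t|=y\}. \]

Start at $\varphi\Psi(u)\in U(\varphi,x)$. The \emph{push of size $s$ at $k$} is the path in $\T(\Sigma)$ obtained by moving two points along
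\[ u_k+B_t/2,\qquad u_{k+1}-B_t/2,\qquad 0\le t\le T, \]
and fixing the others. The moving points stay in a band that contains no other $u_l$, and almost surely they do not collide. At time $T$, reorder the points and reduce their imaginary parts to $[-\pi,\pi)$. This exhibits the endpoint as a point of $U(\varphi',x')$, for a random mapping class $\varphi'$ with $\varphi'c_l=\varphi c_l$ for all $l\ne k$.

Let $\Lambda_t$ be the local time of $\beta$ at $0$, normalized so that $|\beta_t|-\Lambda_t$ is a martingale. The \emph{weight} of the push is $w=\Lambda_T/4$, and the push is \emph{active} if $w>0$. Standard facts about one-dimensional Brownian motion give
\begin{equation}\label{eq:law}
\mathbb P(w>0)=\frac{2s}y,\qquad \mathbb P(w>t\mid w>0)=e^{-4t/y},\qquad \mathbb Ew=\frac s2.
\end{equation}

\begin{lemma}\label{lem:push}
Suppose $y_0\ge y/2$. Let $\gamma=\varphi c_k$ and $\gamma^+=\varphi'c_k$, and fix a curve $\gamma^-$ crossing $\gamma$. Outside an event of probability $O(y^{-1/5})$, the following hold.
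\begin{enumerate}
\item[(i)] $|\varphi^{-1}\varphi'|\le y^6$.
\item[(ii)] If $w=0$, then $\gamma^+=\gamma$.
\item[(iii)] If $w>0$, then $\gamma^+$ crosses $\gamma$ and $|\log\I(\gamma,\gamma^+)-w|\le y^{3/4}$.
\item[(iv)] If $w>0$, then $d_\gamma(\gamma^-,\gamma^+)\ge M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $y$ is large. Put $z_t=u_k-u_{k+1}+B_t$. Then $\re z_t=\beta_t+\delta$ for a constant $\delta$ with $|\delta|<2$.

The curves $\gamma$ and $\gamma^+$ lie in the four-holed sphere $W$ cut out by the other pants curves. Forgetting the fixed points $u_l$ identifies the curves in $W$ with those of a four-punctured sphere of cross-ratio $e^{z_t}$. Let $\tau_t$ be the lift of the path $e^{z_t}\in\CC\setminus\{0,1\}$ to the Teichm\"uller space $\HH$ of this sphere, normalized so that $\gamma$ corresponds to the cusp $\infty$. Then $\im\tau_0\asymp y$.

\emph{Step 1: the height of $\tau_T$.} Let $\rho(z)|dz|$ be the hyperbolic metric of curvature $-1$ on $\CC\setminus2\pi i\ZZ$, and put $A_t=\int_0^t\rho(z_v)^2\,dv$. Define
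\[ \Phi(z)=\log\rho(z)+\log|\sinh(z/2)|-\tfrac12|\re z-\delta|. \]
We claim that $|\nabla\Phi|=O(\rho)$ off the line $\re z=\delta$. Near each puncture of $\CC\setminus\{0,1\}$, the hyperbolic metric is $|d\xi|/(|\xi|\log|1/\xi|)$ in some holomorphic coordinate $\xi$. There $\Phi$ is the sum of $-\log\log|1/\xi|$, whose gradient has norm $\rho$, and a remainder. Near $2\pi i\ZZ$ the remainder has bounded gradient, while $\rho\to\infty$. As $|\re z|\to\infty$ its gradient is $O(e^{-|\re z|})$, while $\rho\asymp1/|\re z|$. The claim follows by periodicity and compactness. We also see that $\Phi(z_0)$ and $\Phi(z_T)$ are $O(\log y)$.

Since $\Delta\log\rho=\rho^2$, the formulas of It\^o and Tanaka give
\begin{align*}
\Phi(z_t)-\Phi(z_0)&=Z_t+\tfrac12A_t-\tfrac12\Lambda_t,\\
\log\im\tau_t-\log\im\tau_0&=Z'_t-\tfrac12A_t.
\end{align*}
Here $Z$ and $Z'$ are continuous local martingales with quadratic variation $O(A_t)$. The exponential martingale inequality shows that, outside an event of probability $2e^{-2y^{1/3}}$,
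\[ |Z_t|\le y^{2/3}+y^{-1/3}\langle Z\rangle_t\qquad\text{for all }t. \]
The same holds for $Z'$. By \eqref{eq:law} we may also assume $\Lambda_T\le y\log^2y$. The first identity now gives $A_T\le2y\log^2y$, and then $A_T=\Lambda_T+O(y^{2/3}\log^2y)$. The second gives
\begin{equation}\label{eq:height}
\log\im\tau_T=-2w+O(y^{2/3}\log^2y).
\end{equation}

\emph{Step 2: word length.} Up to time $T$, the process $y+3-\log|e^{z_t}-1|$ is a positive local martingale with initial value at most $y+3$. It stays below $y^2$ outside an event of probability $O(1/y)$. Together with $|\re z_t|\le y+2$, this bounds the penetration into all three cusps:
\begin{equation}\label{eq:depth}
\im h(\tau_t)=O(y^2)\qquad\text{for all }h\in\mathrm{SL}_2(\ZZ)\text{ and }t\le T.
\end{equation}
The path $\tau$ is a hyperbolic Brownian motion run for time $A_T\le y^2$. Cut it each time it has moved distance $1$ from the previous cut. The durations of these steps are independent and identically distributed, so the expected number of steps before time $y^2$ is $O(y^2)$. Outside an event of probability $O(1/y)$, there are therefore at most $y^3$ pieces. By \eqref{eq:depth}, each piece meets $O(y^2)$ triangles of the Farey tessellation.

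It follows that $z$ is homotopic rel endpoints, in the punctured strip $\{|\re z-\delta|\le y\}\setminus2\pi i\ZZ$, to a polygonal path with $O(y^5)$ edges. We can take its vertices off the imaginary axis, and each edge either horizontal, or vertical of length at most $2\pi$. Along one edge the two points exchange their order at most once and turn through a bounded angle. So each edge changes the marking by one of finitely many mapping classes. This proves (i).

\emph{Step 3: intersection number.} If $\beta$ does not reach $2$ before time $T$, then $w=0$ and $\re z_t>0$ throughout, so $\gamma^+=\gamma$. The probability that $\beta$ reaches $2$ and yet $w<y^{4/5}$ is at most $2/y+4y^{-1/5}$. Discarding this event proves (ii), and lets us assume $w\ge y^{4/5}$ in (iii).

Let $\gamma^+$ correspond to the cusp $p/q$. Choose $h\in\mathrm{SL}_2(\ZZ)$ with $h(p/q)=\infty$, so that $\im h(\tau_T)\asymp y$. By \eqref{eq:height} we have $\im\tau_T<1$, so $q\ne0$. Then
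\[ \im\tau_T=\frac{\im h(\tau_T)}{q^2\,|h(\tau_T)-h(\infty)|^2}. \]
The point $h(\tau_0)$ is within Euclidean distance $1$ of $h(\infty)$. By \eqref{eq:depth}, each of the pieces of the path $h(\tau)$ has Euclidean diameter $O(y^2)$. Hence $1\le|h(\tau_T)-h(\infty)|=O(y^5)$, and so
\[ 2\log|q|=-\log\im\tau_T+O(\log y). \]
Since $\I(\gamma,\gamma^+)=2|q|$, part (iii) follows from \eqref{eq:height}.

\emph{Step 4: twisting.} Consider the first time at which $\beta=2$. On the event that this precedes $T$, the imaginary part $\theta$ of $z$ at that time has a density. This density is bounded by the Cauchy density of the hitting point for unstopped Brownian motion, and so by $1/(\pi(y_0-2))$.

The later increments of $B$ are independent of $\theta$; fix them. Before this time $\re z_t>0$. Replacing $\theta$ by $\theta+2\pi j$ therefore translates the rest of the path $\tau$ by $\pm2j$, and replaces $\gamma^+$ by $T_\gamma^{\pm j}\gamma^+$. If $\gamma^+$ crosses $\gamma$, then by (T3) only $O(1)$ values of $j$ give $d_\gamma(\gamma^-,T_\gamma^{\pm j}\gamma^+)<M$. Integrating over $\theta$ modulo $2\pi$, we see that (iv) costs a further probability $O(1/y)$.
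\end{proof}

\section{The random process}\label{sec:process}

\subsection{The schedule}
Call the indices $m+1$ and $m+3$ \emph{large}, and the other indices in $\{1,\dots,N-1\}$ \emph{small}. The symmetry $k\mapsto N-k$ exchanges the large indices and fixes the middle index $m+2$. For a positive integer $r$, put
\[ D_r=(r+1)^{12}-r^{12}\asymp r^{11}. \]
Let $x^r\in\RR^N$ be the vector with $x^r_{N+1-l}=-x^r_l$ whose gaps are $r^{12}$ at the large indices and $10ND_r$ at the small ones. Set $s^r_k=\sum_{l\le k}(x^{r+1}_l-x^r_l)$. Then $s^r_{N-k}=s^r_k$, and
\begin{equation}\label{eq:sizes}
s^r_k=\min(k,m+1)\,D_r+O(D_r/r)\qquad(k\le m+2).
\end{equation}

\emph{Round $r$} consists of one push of size $s^r_k$ at each index $k$. It leads from a set $U(\varphi,x^r)$ to a set $U(\varphi',x^{r+1})$. The pushes are made in the following order:
\[ \{m+1,m+3\},\quad\{1,N-1\},\ \{2,N-2\},\ \dots,\ \{m,N-m\},\quad\{m+2\}. \]
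We only consider large $r$. The scheduled gaps then change by at most $ND_r$ during the round. So every push has $y_0\ge y/2$, with $y\asymp r^{11}$ at small indices and $y\asymp r^{12}$ at large ones.

Different groups in this list, and different rounds, use independent Brownian motions. The two pushes of a pair are run simultaneously with the \emph{same} Brownian motion, with one exception. Call $r$ \emph{special} if $r=2^{2^j}$ for some integer $j$. In a special round, a pair $\{k,N-k\}$ with $k\le m$ uses a common Brownian motion only until $\beta$ reaches $0$ or $y$. If it reaches $0$, the two pushes are completed one after the other with independent Brownian motions.

Each push by itself has the law described in Section \ref{sec:cylinder}. The two pushes of a pair take place in disjoint bands, so they commute. We record them one after the other, and Lemma \ref{lem:push} applies to each.

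Write $w^r_k$ for the weight of the push at $k$ in round $r$. The weights depend only on the Brownian motions, and those of different rounds are independent. A round is \emph{large} if its pushes at the large indices are active.

\begin{definition}
A sequence of weights $(w^r_k)_{r\ge R}$ is \emph{regular} if the following hold for all $r\ge R$.
\begin{enumerate}
\item[(R0)] The weights $w^r_k$ and $w^r_{N-k}$ are both zero or both positive. They are equal unless $r$ is special and $k$ is small.
\item[(R1)] $w^r_k\le D_r\log^2r$ for small $k$.
\item[(R2)] Each small index is active in some round in $[r,r+\log^2r]$, and some round in $[r,r^2]$ is large.
\item[(R3)] If $r$ is large, then $(r,r+\sqrt r\,]$ contains no large round and $[r,r+\sqrt r\,]$ contains no special round.
\item[(R4)] For every integer $r'\ge r+\sqrt r$,
\[ \sum_{l=r}^{r'-1}\bigl(w^l_{m-1}+w^l_m-w^l_{m+2}\bigr)\ge\frac14\sum_{l=r}^{r'-1}D_l. \]
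\end{enumerate}
\end{definition}

In (R4) we have $r'-r\ge\frac12\sqrt{r'}$. Hence, for an absolute constant $c>0$,
\begin{equation}\label{eq:block}
\sum_{l=r}^{r'-1}D_l=r'^{\,12}-r^{12}\ge c\sqrt{r'}\,D_{r'}.
\end{equation}

\begin{lemma}\label{lem:regular}
The probability that $(w^r_k)_{r\ge R}$ is regular tends to $1$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Condition (R0) holds almost surely. For the others, we show that the failure probabilities are summable.

By \eqref{eq:law}, a small index is active with probability bounded below, and its weight has an exponential tail at scale $D_r$. So (R1) and the first part of (R2) fail at $r$ with probability $O(e^{-c'\log^2r})$, for some $c'>0$.

By \eqref{eq:law} and \eqref{eq:sizes}, round $r$ is large with probability asymptotic to $24(m+1)/r$. So the second part of (R2) fails with probability $O(r^{-2})$, and the first part of (R3) with probability $O(r^{-3/2})$. A given special round $n$ violates the second part of (R3) with probability $O(n^{-1/2})$, which is summable over special $n$.

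Finally, the $l$-th summand on the left of (R4) has mean
\[ \tfrac12\bigl((m-1)+m-(m+1)\bigr)D_l+O(D_l/l). \]
This is at least $D_l/3$ for large $l$, because $m\ge3$. The summands are independent, with exponential tails at scale $D_l\le D_{r'}$. By Bernstein's inequality and \eqref{eq:block}, condition (R4) fails for $(r,r')$ with probability $O(e^{-c'\sqrt{r'}})$. This is summable over all $r<r'$.
\end{proof}

A special round $n$ is \emph{positive} if it is not large and
\[ w^n_k\ge ND_n\quad(k\le m),\qquad \tfrac12D_n\le w^n_k\le D_n\quad(k\text{ small},\ k\ge m+2). \]
It is \emph{negative} if the same holds with $w^n_{N-k}$ in place of $w^n_k$. By \eqref{eq:law} and the rule for special rounds, both events have probability bounded below independently of $n$. So, almost surely, there are infinitely many rounds of each kind.

\subsection{Comparing two lengths}
A \emph{history} from round $R$ to round $n$ records the weights of the pushes in these rounds, together with the successive mapping classes. Thus it gives a sequence of pants decompositions $\varphi P$, in which a push at $k$ can change only the $k$-th curve.

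A history is \emph{good} if its weights can be continued to a regular sequence and every push satisfies (i)--(iv) of Lemma \ref{lem:push}. In (iv), the curve $\gamma^-$ is the one that $\gamma$ replaced, and the condition is omitted if there was no earlier active push at that index. If $\varphi_0$ is the initial mapping class, the \emph{label} of the history is the pair
\[ (\eta,\eta')=(\varphi_0c_m,\ \varphi_0c_{N-m}). \]
The following statement is deterministic.

\begin{proposition}\label{prop:ratio}
There is $R_0$ with the following property. Consider a good history from a round $R\ge R_0$ to a round $n$, with label $(\eta,\eta')$ and final mapping class $\varphi$. Let $X\in U(\varphi,x^{n+1})$. If round $n$ is positive, then $L_X(\eta)\ge2L_X(\eta')>0$. If it is negative, then $L_X(\eta')\ge2L_X(\eta)>0$.
\end{proposition}

\begin{proof}
By symmetry, we may assume that round $n$ is positive. Write $\sigma_k=\varphi c_k$ for the final curves. For each $k$, the successive curves with index $k$ satisfy the hypothesis of Lemma \ref{lem:sequence}, in either order.

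\emph{Step 1: from lengths to intersection numbers.} Suppose that a curve $\alpha\in\varphi_0P$ crosses $\sigma_k$. Then $\sigma_k$ replaced some curve $\sigma_k^-$, and Lemma \ref{lem:sequence}, applied in reverse order, gives $d_{\sigma_k}(\alpha,\sigma_k^-)\le K$. So $d_{\sigma_k}(\alpha,\varphi\bar c_k)$ is independent of $\alpha$, up to a bounded error. It is at most $n^{O(1)}$, by (T4) and Lemma \ref{lem:push}(i). Lemma \ref{lem:length} now gives numbers $1\le\kappa_k\le n^{O(1)}$ such that
\begin{equation}\label{eq:v}
L_X(\alpha)\asymp v(\alpha):=\sum_k\kappa_k\I(\alpha,\sigma_k)
\end{equation}
for every $\alpha\in\varphi_0P$ with $v(\alpha)>0$.

\emph{Step 2: the recursion.} At any moment of the history, let $\gamma_k$ be the current curves, and put
\[ V_k=\log v(\gamma_k)\in[-\infty,\infty),\qquad V_0=V_N=-\infty. \]
We follow these numbers backward in time. At the end of the history they all equal $-\infty$. Undoing an inactive push changes nothing. We claim that undoing an active push at $k$ in round $r$ replaces $V_k$ by
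\begin{equation}\label{eq:rec}
w^r_k+\max(V_{k-1},V_k,V_{k+1},b)+O(r^9).
\end{equation}
Here $b=\log\kappa_k$ if this is the last active push at $k$, and $b=-\infty$ otherwise.

Suppose that the push replaced $\gamma$ by $\gamma^+$. If some $\sigma_l$ crosses $\gamma^+$, then $\gamma^+$ is itself replaced by a curve $\gamma^{++}$. By (R2), this happens no later than round $(r+1)^2$. So $M\le d_{\gamma^+}(\gamma,\gamma^{++})\le r^{O(1)}$, by (T4) and Lemma \ref{lem:push}(i) and (iv). Lemma \ref{lem:sequence} then gives
\[ M_0\le d_{\gamma^+}(\gamma,\sigma_l)\le r^{O(1)}. \]
Thus Lemma \ref{lem:four} applies to every $\sigma_l$, with $\Theta=r^{O(1)}$. Its lower bound shows, by backward induction, that $\sigma_k$ crosses every earlier curve with index $k$. Hence $\gamma^+$ is one of the final curves only for the last active push at $k$. Multiply the inequalities of Lemma \ref{lem:four} by $\kappa_l$, sum over $l$, and take logarithms. Since $y^{3/4}=O(r^9)$, Lemma \ref{lem:push}(iii) gives \eqref{eq:rec}.

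\emph{Step 3: the last round.} Every small index is active in round $n$, and the large ones are not. By \eqref{eq:rec}, at the start of round $n$ we have $V_{m+1}=V_{m+3}=-\infty$ and, up to errors $O(n^9)$,
\begin{equation}\label{eq:base}
V_k\ge ND_n\quad\text{and}\quad\tfrac12D_n\le V_{N-k}\le mD_n\quad(k\le m),\qquad\tfrac12D_n\le V_{m+2}\le D_n.
\end{equation}
Undoing round $r$ decreases each $V_k$ by at most $O(r^9)$. So at all earlier moments, $V_k\ge D_n/4$ for every small $k$. Before round $n$, the term $b$ in \eqref{eq:rec} can be finite only at a large index. There it is $O(\log n)$, and so is dominated by $V_{m+2}$. We may therefore ignore $b$ from now on.

\emph{Step 4: propagating the inequality.} For a large constant $C_1$, define
\[ h(r)=r+C_1\sum_{l<r}l^9+C_1\sum_{\substack{l<r\\ l\text{ special}}}D_l\log^2l. \]
Then $h(r)=O(D_r\log^2r)$. We prove by downward induction that, at the start of each round $r\in[R,n]$,
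\begin{equation}\label{eq:invariant}
V_{N-k}\le V_k-h(r)\qquad\text{for all }k\le m+1.
\end{equation}
The special round preceding $n$ is $\sqrt n$, so $h(n)=O(n^{10})$. Thus \eqref{eq:base} gives the case $r=n$.

Let $r<n$, and undo round $r$. The push at $m+2$ does not affect \eqref{eq:invariant}. Consider a pair $\{k,N-k\}$ with $k\le m$. By (R0), its two pushes are both active or both inactive. The indices $k-1,k,k+1$ are all at most $m+1$. So \eqref{eq:rec} shows that undoing this pair reduces the margin in \eqref{eq:invariant} by at most
\[ |w^r_k-w^r_{N-k}|+O(r^9). \]
The first term vanishes unless $r$ is special, in which case (R1) bounds it by $D_r\log^2r$. If round $r$ is not large, this completes the inductive step.

Suppose that round $r$ is large. It remains to undo the pushes at $m+1$ and $m+3$, which have equal weights. We show that, just before they are undone,
\begin{equation}\label{eq:lead}
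V_{m+2}\le V_m-h(r+1).
\end{equation}
Granting this, $\max(V_{m+2},V_{m+3},V_{m+4})$ is smaller than $\max(V_m,V_{m+1})$ by at least the current margin. By \eqref{eq:rec}, undoing the two pushes then costs a further $O(r^9)$, and \eqref{eq:invariant} follows.

To prove \eqref{eq:lead}, let $r'$ be the first round after $r$ that is large or equal to $n$. By (R3), $r'\ge r+\sqrt r$. Let $Q$ be the value of $\max(V_m,V_{m+1})$ at the start of round $r'$. At that moment,
\[ \max(V_{m+1},V_{m+2},V_{m+3})\le Q+O(r'^{\,9}). \]
Indeed, $V_{m+3}\le V_{m+1}$ by the inductive hypothesis. If $r'=n$, then $V_{m+2}\le V_m$ by \eqref{eq:base}. If $r'$ is large, then $V_{m+2}\le V_{m+1}+O(r'^{\,9})$ by \eqref{eq:rec}, because the pushes at the large indices come first in the round.

Now undo the pushes at small indices in rounds $r'-1,\dots,r$. The numbers $V_{m+1}$ and $V_{m+3}$ do not change, so we arrive at
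\begin{equation}\label{eq:upper}
V_{m+2}\le Q+\sum_{l=r}^{r'-1}w^l_{m+2}+O(r'^{\,10}).
\end{equation}
For a lower bound on $V_m$, begin with the last active push at $m$ in these rounds. Undoing it gives $V_m\ge Q+w-O(r'^{\,9})$, where $w$ is its weight. From then on, undoing an active push at $m-1$ or at $m$ gives that index a value at least $\max(V_{m-1},V_m)$ plus the weight of the push, up to $O(r'^{\,9})$. Stop after undoing the first active push at $m$. By (R2), the pushes at $m-1$ that were not counted lie in $O(\log^2r')$ rounds. Using (R1) for them, we obtain
\begin{equation}\label{eq:lower}
V_m\ge Q+\sum_{l=r}^{r'-1}\bigl(w^l_{m-1}+w^l_m\bigr)-O(D_{r'}\log^4r').
\end{equation}
By \eqref{eq:upper}, \eqref{eq:lower}, (R4) and \eqref{eq:block},
\[ V_m-V_{m+2}\ge\tfrac c4\sqrt{r'}\,D_{r'}-O(D_{r'}\log^4r')\ge h(r+1), \]
provided $R_0$ is large. This proves \eqref{eq:lead} and completes the induction.

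Taking $r=R$ and $k=m$ in \eqref{eq:invariant} gives $v(\eta)\ge e^Rv(\eta')$, and $v(\eta')>0$ by Step 3. The proposition follows from \eqref{eq:v} when $R_0$ is large.
\end{proof}

\section{Discs without radial limits}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
The proof has two parts. Lemma \ref{lem:covers} realizes $S$ as an admissible cover of a sphere $\Sigma$. Lemma \ref{lem:sets} verifies the hypotheses of Proposition \ref{prop:criterion} for the Bers domain $\Omega=\T(\Sigma)$.

\begin{lemma}\label{lem:covers}
Each surface in Theorem \ref{thm:main} is an admissible cover of a sphere with an even number, at least $12$, of punctures.
\end{lemma}

\begin{proof}
In case (i), use the identity.

In case (ii), let $\Sigma$ have $2g+2+2\lfloor p/4\rfloor\ge12$ punctures, and take the double cover branched over $2g+2$ of them. Puncture it at the $4\lfloor p/4\rfloor$ preimages of the others, and at $p-4\lfloor p/4\rfloor\le3$ ramification points.

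In case (iii), let $\nu\ge2$ be the least integer such that $2\nu$ does not divide $p-3$. Then $\nu=O(\log p)$, and $p-4=2\nu j+e$ with $0\le e\le2\nu-2$. For large $p$ we have $2j+4\ge\max(12,2\nu-2)$. Take a rational map of degree $\nu$ with $2\nu-2$ distinct critical values, and let $\Sigma$ have $2j+4$ punctures that include these values. The punctures have $\nu(2j+4)-2(2\nu-2)=2\nu j+4$ unramified preimages. Puncture the cover at these and at $e$ critical points.
\end{proof}

Fix such a cover $S\to\Sigma$, and let $R_0$ be given by Proposition \ref{prop:ratio}. By Lemma \ref{lem:push}, whatever the starting point and the past, the probability that some push after round $n$ violates (i)--(iv) is at most
\[ \epsilon_n=C\sum_{r>n}r^{-11/5}, \]
and $\epsilon_n\to0$. We say that a good history from a round $R\ge R_0$ to a round $n$ has \emph{level $j$} if:
\begin{itemize}
\item round $n$ is positive when $j$ is even, and negative when $j$ is odd;
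\item $\epsilon_n<2^{-j-1}$;
\item its weights, continued by the random weights of the rounds after $n$, form a regular sequence with probability greater than $1-2^{-j-1}$.
\end{itemize}
For a pair of curves $\pi$, let $G(\pi,j)$ be the union of the final sets $U(\varphi,x^{n+1})$ of all histories with label $\pi$ and level $j$. This is an open subset of $\T(\Sigma)$.

\begin{lemma}\label{lem:sets}
The sets $G(\pi,j)$ satisfy (a) and (b) of Proposition \ref{prop:criterion}.
\end{lemma}

\begin{proof}
Let $X\in G(\pi,j)$, and choose a history of level $j$ with label $\pi$ whose final set $U(\varphi,x^{n+1})$ contains $X$. Extend this history by running the process from $X$, starting with round $n+1$. With probability greater than $1-2^{-j}$, the full sequence of weights is regular and every push satisfies (i)--(iv).

By L\'evy's zero--one law, almost surely on this event the conditional probability of regularity, given the weights up to round $n'$, tends to $1$ as $n'\to\infty$. There are also infinitely many positive rounds and infinitely many negative rounds. So some initial part of the extended history has level $j+1$. Hence, with probability greater than $1-2^{-j}$, the process lies in $G(\pi,j+1)$ at the end of some round.

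Each stage of the process is a stopped planar Brownian motion, lifted to the universal cover of a punctured strip and mapped holomorphically to $\T(\Sigma)$. By Theorem \ref{thm:poletsky}, the values of $\omega(\cdot,G(\pi,j+1))$ at the ends of the rounds form a bounded non-negative supermartingale. This function equals $1$ on $G(\pi,j+1)$, so optional stopping gives (a).

For (b), let $G=\bigcup_\pi G(\pi,j)$. Start the process at a sufficiently late round. Lemma \ref{lem:regular} and the argument above show that histories of level $j$ exist, so $G\ne\emptyset$. Multiplying all mapping classes of a history on the left by a fixed one preserves its level. Thus $G$ and $\omega(\cdot,G)$ are invariant under $\Mod(\Sigma)$.

It follows that $-\omega(\cdot,G)$ descends to a bounded plurisubharmonic function on the moduli space of $N+2$ labelled points on the sphere. This space is the complement of finitely many hyperplanes in $\CC^{N-1}$. The function extends across them, and so is constant by Liouville's theorem. Since $G\neq\emptyset$, we get $\omega(\cdot,G)=1$.
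\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F\colon\DD\to\T(\Sigma)$ and $r_j\to1$ be given by Proposition \ref{prop:criterion}. Let $f$ be the composition of $F$ with the map $\T(\Sigma)\to\T(S)$. For almost every $\zeta$, there is a pair $\pi=(\eta,\eta')$ with $F(r_j\zeta)\in G(\pi,j)$ for all large $j$. Let $\tilde\eta$ and $\tilde\eta'$ be the preimages of these curves in $S$. By Proposition \ref{prop:ratio}, both have positive length, and the ratio
\[ \frac{\ell_{f(r_j\zeta)}(\tilde\eta)}{\ell_{f(r_j\zeta)}(\tilde\eta')} \]
is at least $2$ for large even $j$ and at most $1/2$ for large odd $j$.

We may assume that $\zeta$ also satisfies Proposition \ref{prop:shiga}. A limit of $f(r\zeta)$ in $\overline{\T(S)}$ would then be an interior point or a filling lamination $[\mu]$. In the first case the ratio above would converge by continuity. In the second it would converge to $\I(\mu,\tilde\eta)/\I(\mu,\tilde\eta')$. So there is no limit.

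In case (i) we have $f=F$. The last assertion of the theorem follows because the closed disc $f_0$ in Proposition \ref{prop:criterion} is arbitrary, and closed discs are dense for uniform convergence on compact sets.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:nue}]
Almost every radius fails to converge in $\overline{\T(S)}$, so it falls under case (ii) of Proposition \ref{prop:shiga}. It has at least two accumulation points. These are distinct projective classes of transverse measures on its ending lamination.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polar}]
Suppose that a plurisubharmonic function $\psi\not\equiv-\infty$ on $\CC^{p-3}$ equals $-\infty$ on this set. Choose $X\in\T(S)$ with $\psi(X)>-\infty$, and take $f$ as in Theorem \ref{thm:main} with $f(0)=X$. The function $\psi\circ f$ is subharmonic and bounded above. By Corollary \ref{cor:nue} and upper semicontinuity, it tends to $-\infty$ along almost every radius. The sub-mean value inequality and Fatou's lemma then give $\psi(X)=-\infty$, a contradiction.
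\end{proof}

\end{document}
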